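\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\cg}{cong}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\Large Cut Sparsifiers Preserve Multicommodity Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cut sparsifier of an $n$-vertex graph $G$ is a sparse weighted graph whose cuts agree with those of $G$ up to a factor $1\pm\e$. It preserves single-commodity flows to the same accuracy. For multicommodity flows, the known guarantee passes through the flow-cut gap and loses a factor $O(\log n)$ that does not improve with $\e$. We show that the worst-case loss is $\Theta(1+\log n/\log(2/\e))$, which is a constant as soon as $\e$ is polynomially small. The proof approximates an arbitrary metric by a \emph{signed} combination of cuts.

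We also determine the constant. For every fixed integer $k\ge1$, two graphs whose cuts agree to accuracy $\e=n^{-1/(2k)}/\poly(\log n)$ can be routed in each other with congestion $2k-1+o(1)$. Both the congestion and the exponent are optimal, unconditionally. It follows that one pass over a turnstile stream, with $\tilde O(n^{1+1/k})$ bits, suffices to estimate the congestion of every multicommodity demand within a factor arbitrarily close to $2k-1$. This is the tradeoff known for distance oracles, and it is optimal under the Erd\H{o}s girth conjecture.
\end{abstract}

\section{Introduction}

Bencz\'ur and Karger~\cite{BK} showed that all cuts of an undirected graph can be approximated within $1\pm\e$ by a weighted subgraph with $O(n\log n/\e^2)$ edges. Ahn and Guha~\cite{AG} built such a sparsifier in one pass over a stream of edges, and Goel, Kapralov and Khanna~\cite{GKK} did so with $O(\log\log n)$ amortized work per edge. Later algorithms handle deletions~\cite{AGM,KLMMS} and arbitrary changes of weight~\cite{CKL,LMW}. The motivation, as in \cite{GKK}, is that the sparsifier can stand in for the network in design and routing problems.

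Routing problems usually involve many commodities, and then cuts do not determine feasibility. A demand can respect the capacity of every cut and still need congestion $\Theta(\log n)$~\cite{LR,LLR,AR}. Accordingly, algorithms that use a cut sparsifier for multicommodity flow pay this flow-cut gap (see, e.g., \cite{KLOS}). For constant $\e$ the loss is real, since a constant-degree expander sparsifies the complete graph and needs paths of length $\Omega(\log n)$ to route it. The flow-cut argument gives nothing better when the sparsifier is more accurate. In this paper we determine how much accurate cut values reveal about multicommodity flows.

\paragraph{Our results:}
Let $\Lambda(n,\e)$ be the largest congestion needed to route the edges of $G$ in $H$, over all pairs of $n$-vertex weighted graphs whose cuts agree within a factor $1+\e$. Equivalently, it is the largest factor by which the congestion of a demand can differ between two such graphs. We prove that
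\[
\Lambda(n,\e)=\Theta\Big(1+\frac{\log n}{\log(2/\e)}\Big)\qquad\text{for all }0<\e\le1.
\]
For polynomially small $\e$ we find the limiting value. If $a>0$ and $1/(2a)$ is not an integer, then
\[
\lim_{n\to\infty}\Lambda(n,n^{-a})=2\Big\lceil\frac1{2a}\Big\rceil-1 .
\]
These bounds have the following consequences and extensions.
\begin{enumerate}
\item They hold for \emph{every} cut sparsifier, however it was produced. Any algorithm that outputs $\tilde O(n/\e^2)$ edges, run with $\e$ slightly below $n^{-1/(2k)}$, gives a graph with $\tilde O(n^{1+1/k})$ edges that preserves the congestion of every demand up to a factor $(1+\eta)(2k-1)$ in each direction. This applies without change to the one-pass algorithm of~\cite{GKK}.
\item One pass over a turnstile stream and $\tilde O(n^{1+1/k})$ bits give a $(1+\eta)(2k-1)$-approximation to the congestion of all demands at once (Theorem~\ref{thm:stream}). Any fixed ratio below $2k+1$ needs $\Omega(n^{1+1/k})$ bits, unconditionally for $k=1,2,3,5$ and under the girth conjecture for other $k$.
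\item With $\tilde O(n)$ bits the best ratio is $\Theta(\log n/\log\log n)$, unconditionally (Corollary~\ref{cor:semi}).
\item Every spectral sparsifier preserves the sum of squared edge lengths in every metric space, and hence multicommodity flows with quadratic costs, up to $O(\Lambda(n,\e)^2)$ (Theorem~\ref{thm:spectral}).
\end{enumerate}

The flow-cut gap is logarithmic because writing a metric as a \emph{nonnegative} combination of cuts costs logarithmic distortion. A sparsifier, however, controls each cut from both sides, so negative coefficients may also be used, as long as the cancellation is small compared with $1/\e$. We show that cancellation $n^{O(1/k)}\log n$ brings the distortion down to $O(k)$ (Theorem~\ref{thm:embed}).

Our results concern congestion. They do not bound the lengths of flow paths, and the streaming algorithm returns values rather than routings.

\paragraph{Related Work:}
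If one is free to design the subgraph, the existence of a sparse subgraph that preserves flows can be read off from two known theorems. Matou\v{s}ek~\cite{Mat} embeds every metric in $\ell_\infty^{\tilde O(n^{1/k})}$ with distortion $2k-1$, and Jambulapati, Lee, Liu and Sidford~\cite{JLLS} sparsify sums of norms. That argument says nothing about a given cut sparsifier, such as the one produced by a linear sketch. Our contribution is that cut values alone suffice.

Chuzhoy and Parter~\cite{CP} construct low-congestion spanners with $n^{1+O(1/k)}$ edges. These control path lengths, but lose a factor $n^{O(1/k)}$ in congestion. Flow sparsifiers in the sense of~\cite{LM,AGK} reduce the number of vertices and address a different question. When $G$ is complete, our bound is closely related to Chung's eigenvalue bound on the diameter~\cite{Chung}. Naor~\cite{Naor} suggested studying sparsification for non-Euclidean distances. For distances themselves, the known one-pass algorithms with deletions have polynomial stretch~\cite{FKN}, in contrast with item 2.

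We use the random partitions of~\cite{CKR,FRT} as analyzed by Mendel and Naor~\cite{MN}, who also assign each point to the first partition in which it is padded. The constant $2k-1$ comes from the clustering of Thorup and Zwick~\cite{TZ} and Baswana and Sen~\cite{BS}. The tight examples adapt Alon's pseudorandom triangle-free graphs~\cite{Alon}, and the space lower bound adapts the girth argument of~\cite{Mat,TZ}.

\paragraph{Organization:}
Section~\ref{sec:prelim} fixes notation and recalls flow duality and random partitions. Section~\ref{sec:signed} constructs signed cut embeddings and proves the upper bound for all $\e$. Section~\ref{sec:tight} gives the sharp constant, Section~\ref{sec:stream} the streaming bounds, and Section~\ref{sec:spectral} the spectral analogue.

\section{Preliminaries}\label{sec:prelim}

All graphs are undirected and live on a set $V$ of $n\ge2$ vertices. A graph $G$ assigns a weight $G_{uv}\ge0$ to each unordered pair. For a symmetric function $f$ we write $G(f)=\sum_{\{u,v\}}G_{uv}f(u,v)$. For $x:V\to\mathbb R$ let $\nabla x(u,v)=x(u)-x(v)$, and for $S\subseteq V$ let $\delta_S=|\nabla\one_S|$. Thus $G(\delta_S)$ is the value of a cut, and $G((\nabla x)^2)=x^TL_Gx$ is the Laplacian form. Given a metric $d$ on $V$, we write $B(u,t)$ for the closed ball and $G[d>r]$ for the weight of the pairs at distance greater than $r$. The notation $\tilde O$ hides factors polynomial in $\log n$ and $1/\eta$.

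\begin{definition}
Graphs $G$ and $H$ are \emph{$\e$-close} if $|G(f)-H(f)|\le\e\min\{G(f),H(f)\}$ for every $f=\delta_S$. They are \emph{spectrally $\e$-close} if this holds for every $f=(\nabla x)^2$.
\end{definition}

We call $H$ an \emph{$\e$-sparsifier} of $G$ if $H(\delta_S)\in(1\pm\e)G(\delta_S)$ for all $S$. For $\e\le1/2$ this makes the two graphs $2\e$-close.

A demand $D$ is also a graph. Its \emph{congestion} $\cg_H(D)\in[0,\infty]$ is the least $c$ for which $D_{uv}$ units of flow can be sent between all pairs $u,v$ simultaneously, with load at most $cH_e$ on each edge $e$. We define $\Lambda(n,\e)$ as the supremum of $\cg_H(G)$ over $\e$-close pairs. Linear programming duality gives the following criterion.

\begin{theorem}[\cite{Iri,OK}]\label{thm:dual}
$\cg_H(D)\le c$ if and only if $D(d)\le c\,H(d)$ for every metric $d$ on $V$.
\end{theorem}

In particular,
\begin{equation}\label{eq:compose}
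\cg_H(D)\le\cg_H(G)\cdot\cg_G(D).
\end{equation}

\subsection{Random Partitions}

Fix a metric $d$ and put $\theta_R(u)=\ln\big(|B(u,R)|/|B(u,R/8)|\big)\in[0,\ln n]$. For every $a>0$, the sum over the scales $R\in a2^{\Z}$ telescopes:
\begin{equation}\label{eq:tele}
\sum_{R\in a2^{\Z}}\theta_R(u)=3\ln n .
\end{equation}
We write $P(u)$ for the part of a partition $P$ that contains $u$.

\begin{lemma}[{\cite[Lemma 3.1]{MN}}]\label{lm:MN}
For every $R>0$ there is a random partition $P$ of $V$ into parts of diameter at most $R$ such that, for all $u\in V$ and $0<t\le R/8$,
\[
\Pr[B(u,t)\subseteq P(u)]\ \ge\ e^{-16t\theta_R(u)/R}\ \ge\ 1-16t\theta_R(u)/R .
\]
\end{lemma}

We call this the \emph{random partition at scale $R$}. For a pair at distance $t=d(u,v)$ define
\[
\sigma_R(u,v)=\begin{cases}1&\text{if }R<8t,\\ 48t\,(\theta_R(u)+\theta_R(v))/R&\text{if }R\ge8t.\end{cases}
\]
By Lemma~\ref{lm:MN}, the partition separates $u$ from $v$ with probability at most $\sigma_R(u,v)$.

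\begin{lemma}\label{lm:sigma}
Both $\sum_{R\in2^{\Z}}R\,\sigma_R(u,v)$ and $\int_0^\infty\sigma_R(u,v)\,dR$ are $O(\log n)\,d(u,v)$.
\end{lemma}
\begin{proof}
By \eqref{eq:tele}, $\sum_{R\in a2^{\Z}}R\sigma_R(u,v)\le16t+288t\ln n$ for every $a>0$. Integrating this sum against $da/a$ over $[1,2]$ gives $\int_0^\infty\sigma_R(u,v)\,dR$.
\end{proof}

\section{Signed Cut Embeddings}\label{sec:signed}

By Theorem~\ref{thm:dual}, we have to compare $G(d)$ with $H(d)$ using only cut values. Consider first a single scale $R$, and suppose that we want to count the edges longer than $R$. The usual method counts the edges that cross a random partition. This also counts many short edges, which is the source of the logarithmic loss. We would rather count only the edges that leave a part $C$ from a set $A$ deep inside it, since these edges are all long. Such edges do not form a cut, but for $A\subseteq C$ we have
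\begin{equation}\label{eq:three}
\tfrac12\big(\delta_A+\delta_C-\delta_{C\setminus A}\big)(u,v)=\one[u\in A,\,v\notin C]+\one[v\in A,\,u\notin C].
\end{equation}
The following procedure draws enough partitions for most vertices to lie deep inside some part, and uses each vertex only once.

\begin{description}
\item[Function:] \textsc{LongEdges}$(R,k)$
\item[Input:] A scale $R>0$ and a real $k\ge16$. Set $r=R/k$ and $T=\lceil n^{32/k}\rceil$.
\item[Output:] Two nonnegative combinations of cuts, $F_R^+$ and $F_R^-$.
\item[1.] For $i=1,\dots,T$, draw a random partition $P_i$ at scale $R$ and a uniform $\rho_i\in[r,2r]$, all independently. Call $u$ \emph{padded} in trial $i$ if $B(u,\rho_i)\subseteq P_i(u)$.
\item[2.] For $C\in P_i$, let $A_{i,C}$ consist of the vertices of $C$ that are padded in trial $i$ and in no earlier trial.
\item[3.] Return $F_R^+=\frac12\sum_{i,C}(\delta_{A_{i,C}}+\delta_C)$ and $F_R^-=\frac12\sum_{i,C}\delta_{C\setminus A_{i,C}}$.
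\end{description}

The next two lemmas show that $F_R=F_R^+-F_R^-$ detects long edges, and that there is little cancellation in it.

\begin{lemma}\label{lm:detect}
We have $0\le F_R\le2$. If $d(u,v)\le R/k$ then $F_R(u,v)=0$, and if $d(u,v)>R$ then $\E F_R(u,v)\ge1$.
\end{lemma}
\begin{proof}
The sets $A_{i,C}$ are pairwise disjoint, so \eqref{eq:three} gives $0\le F_R\le2$. If $u\in A_{i,C}$ then $B(u,r)\subseteq C$, which gives the second claim. If $d(u,v)>R$, no part contains both vertices, so $F_R(u,v)$ counts those of $u,v$ that are padded in some trial. By Lemma~\ref{lm:MN} with $t=2r$, each trial pads a given vertex with probability at least $n^{-32/k}$. Hence $\E F_R(u,v)\ge2(1-1/e)\ge1$.
\end{proof}

\begin{lemma}\label{lm:cancel}
$\E F_R^+(u,v)\le2T\sigma_R(u,v)$.
\end{lemma}
\begin{proof}
Call a trial \emph{bad} if it separates $u$ from $v$ or pads exactly one of them, and let $N$ be the number of bad trials. Then $\sum_{i,C}\delta_C(u,v)\le2N$. The sum $\sum_{i,C}\delta_{A_{i,C}}(u,v)$ is at most $2$ by disjointness, and it vanishes if $N=0$. So $F_R^+(u,v)\le2N$, and it suffices to show that a trial $(P,\rho)$ is bad with probability at most $\sigma_R(u,v)$.

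We may assume that $t=d(u,v)\le R/8$. Separation has probability at most $16t\theta_R(u)/R$. Let $g(x)$ be the distance from $x$ to $V\setminus P(x)$, so that $x$ is padded exactly when $g(x)>\rho$. Suppose that $P(u)=P(v)$ and exactly one of the two vertices is padded. Then $\min\{g(u),g(v)\}\le2r$. This event depends only on $P$, and has probability at most $32r(\theta_R(u)+\theta_R(v))/R$. In addition $\rho$ lies between $g(u)$ and $g(v)$. These differ by at most $t$, so given $P$ this has probability at most $t/r$. Adding the two cases gives the bound.
\end{proof}

\begin{theorem}\label{thm:embed}
For every $n$-point metric $d$ and every $k\ge16$ there are nonnegative combinations of cuts $f^+,f^-$ with
\[
d\le f^+-f^-\le4k\,d\qquad\text{and}\qquad f^-\le f^+\le O(n^{32/k}\log n)\,d .
\]
\end{theorem}
\begin{proof}
Put $f^\pm=\sum_{R\in2^{\Z}}R\,\E F_R^\pm$. Since $F_R\ge0$, Lemmas~\ref{lm:cancel} and~\ref{lm:sigma} give convergence and the second pair of inequalities. For a pair at distance $t$, Lemma~\ref{lm:detect} shows that $f^+-f^-$ is at least $\sum_{R<t}R\ge t$ and at most $\sum_{R<kt}2R\le4kt$.
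\end{proof}

\begin{theorem}\label{thm:general}
$\Lambda(n,\e)=O(1+\log n/\log(2/\e))$ for all $0<\e\le1$.
\end{theorem}
\begin{proof}
Let $G,H$ be $\e$-close and let $d$ be a metric. Applying closeness to each cut in $f^+$ and $f^-$,
\[
G(d)\le G(f^+-f^-)\le H(f^+-f^-)+\e H(f^++f^-)\le\big(4k+O(\e\,n^{32/k}\log n)\big)H(d).
\]
Take $k=16+64\ln n/\ln(2/\e)$. Then $n^{32/k}\le\sqrt{2/\e}$, so the second term is $O(\sqrt\e\log n)=O(k)$. Theorem~\ref{thm:dual} completes the proof.
\end{proof}

\section{A Tight $(2k-1)$-Congestion Bound}\label{sec:tight}

In this section we replace \textsc{LongEdges} by a sharper test for long edges, which checks membership in lists of length about $n^{1/k}$. Treating each list entry as a separate cut would require $\e\approx n^{-1/k}$, and hence sparsifiers with $n^{1+2/k}$ edges. The main point is that the error grows only with the square root of the list length.

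Call a $0/1$ matrix on $X\times X$ an \emph{$s$-test} if it or its transpose has the form
\[
M(u,v)=\one[u\in U\text{ and }p(u)\in N(v)],
\]
where $U\subseteq X$, the map $p$ gives each point of $U$ a label, and each $N(v)$ is a set of at most $s$ labels. From now on $k$ is an integer with $1\le k\le n$, and $s=4n^{1/k}\ln n$.

\begin{lemma}\label{lm:labels}
Let $(X,d)$ be a metric space with at most $n$ points, and let $r>0$. There is a $0/1$ matrix $M$ that is a sum of $2k$ $s$-tests and satisfies $M(u,v)=1$ if $d(u,v)\le r$, and $M(u,v)=0$ if $d(u,v)>(2k-1)r$.
\end{lemma}
\begin{proof}
We first choose sets $X=A_0\supseteq A_1\supseteq\dots\supseteq A_k=\emptyset$ such that, for all $v\in X$ and $0\le j<k$,
\begin{equation}\label{eq:hit}
A_{j+1}\cap B(v,(j+1)r)=\emptyset\quad\Longrightarrow\quad|A_j\cap B(v,(j+1)r)|\le s .
\end{equation}
For $j\le k-2$, let $A_{j+1}$ keep each point of $A_j$ independently with probability $n^{-1/k}$. For such $j$ and a fixed $v$, \eqref{eq:hit} fails with probability at most $(1-n^{-1/k})^s\le n^{-4}$. For $j=k-1$ it can fail only if $|A_{k-1}|>s$, which by Markov's inequality has probability at most $1/(4\ln n)$. As $n^{-2}+1/(4\ln n)<1$, suitable sets exist.

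Let $\ell(v)$ be the least $j$ for which the left side of \eqref{eq:hit} holds, and put $N(v)=A_{\ell(v)}\cap B(v,(\ell(v)+1)r)$. Then $|N(v)|\le s$. By minimality, for each $j\le\ell(v)$ we can choose a point $p_j(v)\in A_j\cap B(v,jr)$. Define
\[
M(u,v)=\begin{cases}\one[p_{\ell(v)}(u)\in N(v)]&\text{if }\ell(u)\ge\ell(v),\\ \one[p_{\ell(u)}(v)\in N(u)]&\text{if }\ell(u)<\ell(v).\end{cases}
\]
Splitting by the case and by the value of $j=\min\{\ell(u),\ell(v)\}$ writes $M$ as a sum of $2k$ $s$-tests, in which points of other levels get empty lists.

Consider the first case, with $j=\ell(v)$; the second is symmetric. If $d(u,v)\le r$, then $d(p_j(u),v)\le(j+1)r$, so $M(u,v)=1$. If $M(u,v)=1$, then $d(u,v)\le jr+(j+1)r\le(2k-1)r$.
\end{proof}

The next lemma is a form of Littlewood's mixed-norm inequality; see \cite{AN} for related estimates on the cut norm.

\begin{lemma}\label{lm:sqrt}
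Let $\Delta$ be a real symmetric matrix on $X\times X$ with zero diagonal, such that $|\Delta(\delta_S)|\le\tau$ for all $S\subseteq X$. Then every $s$-test $M$ satisfies $|\sum_{u,v}\Delta_{uv}M(u,v)|\le24\sqrt{2s}\,\tau$.
\end{lemma}
\begin{proof}
For disjoint sets $A,A'$ we have $\sum_{u\in A,v\in A'}\Delta_{uv}=\frac12\Delta(\delta_A+\delta_{A'}-\delta_{A\cup A'})$, which is at most $\frac32\tau$ in absolute value. Let $x,y\in\{-1,0,1\}^X$, and let $W$ be a uniformly random subset of $X$. Since the diagonal vanishes,
\[
x^T\Delta y=4\,\E\sum_{u\in W,\,v\notin W}\Delta_{uv}x_uy_v .
\]
The inner sum splits, according to signs, into four sums over pairs of disjoint sets. Hence $|x^T\Delta y|\le24\tau$.

By symmetry of $\Delta$ we may assume that $M$ is not transposed. For a label $c$ put $z_{cv}=\sum_{u\in U:\,p(u)=c}\Delta_{uv}$, and let $\xi_c$ be independent random signs. The Cauchy--Schwarz and Khintchine inequalities give
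\[
\Big|\sum_v\sum_{c\in N(v)}z_{cv}\Big|\le\sqrt s\sum_v\Big(\sum_cz_{cv}^2\Big)^{1/2}\le\sqrt{2s}\;\E\sum_v\Big|\sum_c\xi_cz_{cv}\Big| .
\]
For fixed signs the last sum equals $x^T\Delta y$, where $x_u=\xi_{p(u)}$ on $U$, $x_u=0$ elsewhere, and $y_v$ is the sign of $\sum_c\xi_cz_{cv}$.
\end{proof}

Applied directly to $G-H$, Lemma~\ref{lm:sqrt} would charge for all edges at every scale. We avoid charging for short edges by contracting small clusters first.

\begin{lemma}\label{lm:scale}
Let $G,H$ be $\e$-close, let $d$ be a metric, and let $r>0$ and $0<\beta<1/2$. Then
\[
G\big[d>(2k-1+2\beta)r\big]\le H\big[d>(1-2\beta)r\big]+O(\e k\sqrt s)\,H(\sigma_{\beta r}).
\]
\end{lemma}
\begin{proof}
Some outcome $P$ of the random partition at scale $\beta r$ is crossed by edges of total $H$-weight $w\le H(\sigma_{\beta r})$. Choose a representative in each part. Let $X$ be the set of representatives, and let $\pi u$ be the representative of $P(u)$. Take $M$ from Lemma~\ref{lm:labels} for $(X,d)$ and put
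\[
F(u,v)=1-\tfrac12\big(M(\pi u,\pi v)+M(\pi v,\pi u)\big).
\]
Since $|d(\pi u,\pi v)-d(u,v)|\le2\beta r$, we have
\[
\one[d>(2k-1+2\beta)r]\le F\le\one[d>(1-2\beta)r].
\]
So it is enough to bound $G(F)-H(F)$.

For distinct $x,y\in X$, let $\Delta_{xy}$ be the $G$-weight minus the $H$-weight between $P(x)$ and $P(y)$, and set $\Delta_{xx}=0$. A cut of $X$ corresponds to a cut of $V$ all of whose edges cross $P$. Therefore $|\Delta(\delta_S)|\le\e w$ for all $S\subseteq X$. The function $F$ vanishes inside each part, so
\[
G(F)-H(F)=\tfrac12\sum_{x,y\in X}\Delta_{xy}\big(1-M(x,y)\big).
\]
The all-ones matrix is an $s$-test. Applying Lemma~\ref{lm:sqrt} $2k+1$ times bounds the right side by $O(k\sqrt s\,\e w)$.
\end{proof}

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c_0>0$ such that, for all $0<\eta\le1$ and integers $1\le k\le n$,
\[
\Lambda(n,\e^*)\le(1+\eta)(2k-1),\qquad\text{where}\quad\e^*=\frac{c_0\,\eta^2}{k\,n^{1/(2k)}\ln^{3/2}n}.
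\]
\end{theorem}
\begin{proof}
Integrate Lemma~\ref{lm:scale} over $r\in(0,\infty)$. Since $\int_0^\infty G[d>ar]\,dr=G(d)/a$, Lemma~\ref{lm:sigma} gives
\[
\frac{G(d)}{2k-1+2\beta}\le\Big(\frac1{1-2\beta}+O\Big(\frac{\e^*k\sqrt s\log n}{\beta}\Big)\Big)H(d).
\]
Take $\beta=\eta/20$. For small enough $c_0$ the $O(\cdot)$ term is at most $\eta/2$. Then
\[
G(d)\le(2k-1)(1+\tfrac\eta{10})(1+\tfrac\eta9+\tfrac\eta2)H(d)\le(1+\eta)(2k-1)H(d),
\]
and Theorem~\ref{thm:dual} applies.
\end{proof}

Both upper bounds are tight, even for spectrally close graphs. The examples are constructed in Appendix~\ref{app:lower}.

\begin{lemma}\label{lm:lower}
(a) For fixed $k$ and $n\to\infty$, there are spectrally $O(n^{-1/(2k)})$-close graphs with $\cg_H(G)\ge2k+1-o(1)$.

(b) For all $n$ and $0<\e\le1$, there are spectrally $\e$-close graphs with $\cg_H(G)=\Omega(1+\log n/\log(2/\e))$.

In both cases $H$ can be taken to be a reweighted subgraph of $G$.
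\end{lemma}

\begin{corollary}
$\Lambda(n,\e)=\Theta(1+\log n/\log(2/\e))$ for $0<\e\le1$. If $a>0$ and $1/(2a)$ is not an integer, then $\Lambda(n,n^{-a})\to2\lceil1/(2a)\rceil-1$.
\end{corollary}
\begin{proof}
The first claim combines Theorem~\ref{thm:general} and Lemma~\ref{lm:lower}(b). For the second, let $k=\lceil1/(2a)\rceil$. As $a>1/(2k)$, Theorem~\ref{thm:sharp} applies for each fixed $\eta$ and large $n$. If $k\ge2$ then $a<1/(2k-2)$, and Lemma~\ref{lm:lower}(a) with $k-1$ gives the lower bound. If $k=1$, take $G=H$.
\end{proof}

\section{A One-pass $\tilde O(n^{1+1/k})$-Space Algorithm for Multicommodity Flows}\label{sec:stream}

An \emph{$\alpha$-flow oracle} for $G$ is a summary from which one can compute, for every demand $D$, a number $\est(D)$ with
\[
\cg_G(D)/\alpha\le\est(D)\le\cg_G(D).
\]
A \emph{turnstile stream} consists of $\poly(n)$ integer changes to edge weights, each of absolute value at most $\poly(n)$, such that the final weights are nonnegative. We use the following result of Lin, Mirrokni and Woodruff.

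\begin{theorem}[{\cite[Theorem 1.1]{LMW}}]\label{thm:LMW}
There is a one-pass turnstile algorithm with $\tilde O(n/\e^2)$ bits of space and $\tilde O(1)$ time per update that outputs an $\e$-sparsifier with probability $1-1/\poly(n)$.
\end{theorem}

Routing $D$ in the sparsifier may err by a factor $2k-1$ in either direction, which gives only $\alpha\approx(2k-1)^2$. We save one of these factors by routing $D$ in the best graph that is consistent with the sparsifier.

\begin{description}
\item[Algorithm 1 (A One-Pass Flow Oracle)]
\item[Input:] A turnstile stream defining $G$, an integer $k$, and $0<\eta\le1$.
\item[1.] Set $\e=\e^*/3$, and compute an $(\e/2)$-sparsifier $H$ of $G$.
\item[2.] Let $\mathcal K$ be the set of all graphs $G'$ on $V$ of which $H$ is an $\e$-sparsifier.
\item[3.] On a query $D$, return $\est(D)=\inf_{G'\in\mathcal K}\cg_{G'}(D)$.
\end{description}

\begin{theorem}\label{thm:stream}
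For $1\le k\le\log_2n$ and $0<\eta\le1$, a $(1+\eta)(2k-1)$-flow oracle can be built with high probability in one pass over a turnstile stream, using $\tilde O(n^{1+1/k})$ bits and $\tilde O(1)$ time per update. For insertions and deletions of unweighted edges, the same space and ratio can be achieved with polynomial query time.
\end{theorem}
\begin{proof}
The resource bounds are those of Theorem~\ref{thm:LMW}. Since $G\in\mathcal K$, we have $\est(D)\le\cg_G(D)$. The cuts of two members of $\mathcal K$ differ by a factor at most $(1+\e)/(1-\e)\le1+\e^*$. By Theorem~\ref{thm:sharp} and \eqref{eq:compose}, every $G'\in\mathcal K$ therefore satisfies $\cg_G(D)\le(1+\eta)(2k-1)\cg_{G'}(D)$.

Step 3 maximizes $\lambda$ subject to $G'\in\mathcal K$ and to $\lambda D$ being routable in $G'$. This is a linear program, but it has exponentially many constraints. For unweighted streams we instead use \cite{KLMMS}, which finds $H$ with $(1-\e/2)L_G\preceq L_H\preceq(1+\e/2)L_G$ in one pass, $\tilde O(n/\e^2)$ bits and polynomial time. We replace $\mathcal K$ by its subset
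\[
\mathcal K'=\{G':(1-\e)L_{G'}\preceq L_H\preceq(1+\e)L_{G'}\}.
\]
This set still contains $G$, so the analysis is unchanged, and the program is now semidefinite.

To solve it, keep only the pairs that lie within a component of $H$; a demand between components has infinite congestion. Scale $D$ so that its largest entry is $1$, which makes the optimal $\lambda$ at least $1/\poly(n)$. The nonzero eigenvalues of $L_G$ are at least $1/\poly(n)$. So $\mathcal K'$ contains a cube of side $\e/\poly(n)$ with a corner at $G$, and it lies in a ball of radius $\poly(n)$. The function $G'\mapsto1/\cg_{G'}(D)$ is concave and is evaluated by linear programming. The ellipsoid method thus maximizes it over $\mathcal K'$, within a factor $1+\eta$, in polynomial time. Rescaling $\eta$ absorbs this factor.
\end{proof}

The space bound covers the pass and the stored summary. Answering a query uses additional working memory.

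We now show that the summary cannot be much smaller, regardless of how it is computed.

\begin{theorem}\label{thm:space}
Suppose that some $n$-vertex graph $\Gamma$ has $N$ edges and girth at least $2k+2$. Let $b\ge3$ be an integer and let $\alpha<(1-2/b)(2k+1)$. A scheme that produces an $\alpha$-flow oracle with probability $2/3$ for each subgraph of $\Gamma$ needs $\Omega(N/b^2)-O(1)$ bits.
\end{theorem}
\begin{proof}
Form $m=\lfloor N/b\rfloor$ disjoint blocks of $b$ edges, and consider the subgraphs that have one edge from each block. By the Chernoff bound, at most an $e^{-m/(3b)}$ fraction of them share $2m/b$ or more edges with a given one. So we can greedily choose a family of at least $e^{m/(3b)}$ of them in which any two share fewer than $2m/b$ edges.

Let $G\ne G'$ belong to the family, and let $d$ be the hop distance in $G$, truncated at $2k+1$. By the girth assumption every edge of $G'\setminus G$ has length $2k+1$. Hence $\cg_G(G')\ge G'(d)/G(d)>\alpha$, whereas $\cg_{G'}(G')\le1$. No summary can therefore be an $\alpha$-flow oracle for both graphs. Some fixing of the random bits succeeds on two thirds of the family, and these graphs get distinct summaries.
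\end{proof}

The Erd\H{o}s girth conjecture asserts that $N=\Omega(n^{1+1/k})$ is attainable, and it is known for $k=1,2,3,5$ (see \cite{TZ}). The standard deletion argument gives $N=\Omega(n^{1+1/(2k+1)})$ for all $k$.

\begin{corollary}\label{cor:semi}
The best ratio of a flow oracle with $n\poly(\log n)$ bits is $\Theta(\log n/\log\log n)$, and it is attained in one pass over a turnstile stream.
\end{corollary}
\begin{proof}
For the upper bound, run Algorithm 1 with $\e=1/\log n$ and use Theorem~\ref{thm:general} in its analysis. For the lower bound, apply Theorem~\ref{thm:space} with $b=4$ and $k=\lceil\alpha\rceil$.
\end{proof}

\section{A Spectral Analogue}\label{sec:spectral}

For spectrally close graphs we can replace the sets in \eqref{eq:three} by Lipschitz functions. This gives control of squared distances.

\begin{theorem}\label{thm:spectral}
If $G,H$ are spectrally $\e$-close, $0<\e\le1$, then for every metric $d$,
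\[
G(d^2)\le O\big((1+\log n/\log(2/\e))^2\big)\,H(d^2).
\]
\end{theorem}
\begin{proof}
Let $k=32+288\ln n/\ln(2/\e)$ and $T=\lceil n^{48/k}\rceil$, so that $T^3=O(\e^{-1/2})$. At scale $R$ put $r=R/k$, and draw independent random partitions $P_1,\dots,P_T$. For $C\in P_i$, let $g(u)$ be the distance from $u$ to $V\setminus C$, and define
\[
\psi_{i,C}=\min\{1,g/r\},\qquad\chi_{i,C}=\min\{1,\max\{0,g/r-2\}\},\qquad\phi_{i,C}=\chi_{i,C}\prod_{j<i}(1-\chi_j),
\]
where $\chi_j=\sum_{C\in P_j}\chi_{j,C}\le1$. The sum $\sum_{i,C}\phi_{i,C}(u)=1-\prod_i(1-\chi_i(u))$ is at most $1$. It equals $1$ if $B(u,3r)\subseteq P_i(u)$ for some $i$, which happens with probability at least $1-1/e$.

Since $\psi_{i,C}=1$ wherever $\phi_{i,C}>0$, the function $F_R=\sum_{i,C}\nabla\phi_{i,C}\nabla\psi_{i,C}$ can be written as
\[
F_R(u,v)=\sum_{i,C}\Big(\phi_{i,C}(u)(1-\psi_{i,C}(v))+\phi_{i,C}(v)(1-\psi_{i,C}(u))\Big).
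\]
If $\phi_{i,C}(u)>0$, then $\psi_{i,C}(v)=1$ when $d(u,v)\le r$, and $\psi_{i,C}(v)=0$ when $d(u,v)>R$. So $F_R$ has the three properties in Lemma~\ref{lm:detect}, and $f=3\sum_{R\in2^{\Z}}R^2\,\E F_R$ satisfies $d^2\le f\le8k^2d^2$. Applying spectral closeness to $\phi_{i,C}\pm\psi_{i,C}$ gives
\[
|G(F_R)-H(F_R)|\le\tfrac\e2H(Q_R),\qquad Q_R=\sum_{i,C}\big((\nabla\phi_{i,C})^2+(\nabla\psi_{i,C})^2\big).
\]

To bound $Q_R$, fix a pair $u,v$ at distance $t$ and put $Y_i=\sum_C(|\nabla\chi_{i,C}|+|\nabla\psi_{i,C}|)$. The product rule gives $\sum_C|\nabla\phi_{i,C}|\le\sum_{j\le i}Y_j$, and hence $Q_R\le2T^2\sum_iY_i^2$. At most two parts contribute to $Y_i$, so $Y_i\le4\min\{1,t/r\}$. Moreover $Y_i=0$ if $B(u,3r+t)\subseteq P_i(u)$. For $R\ge32t$, Lemma~\ref{lm:MN} therefore yields
\[
\E Y_i^2\le16\min\{1,t/r\}^2\cdot\frac{16(3r+t)\theta_R(u)}R=O\Big(\frac{kt^2\theta_R(u)}{R^2}\Big).
\]
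For $R<32t$ we use $Y_i\le4$. By \eqref{eq:tele}, $\sum_RR^2\,\E Q_R=O(T^3k\log n)\,d^2$. Thus
\[
G(d^2)\le G(f)\le H(f)+O(\e T^3k\log n)H(d^2)=O(k^2)H(d^2).\qedhere
\]
\end{proof}

\begin{remark}
By convex duality, the minimum of $\sum_e\mathrm{load}(e)^2/G_e$ over routings of $D$ equals $\sup_d\,(2D(d)-G(d^2))$. So spectral sparsifiers preserve this cost up to the factor in Theorem~\ref{thm:spectral}. The graphs and metric in the proof of Lemma~\ref{lm:lower}(b) show that the theorem is tight.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lm:lower}}\label{app:lower}

\begin{proof}[Proof of part (a)]
Let $q$ be the largest power of $2$ with $2q^{2k}\le n$, so that $q=\Theta(n^{1/(2k)})$. We build the graphs on the group $Z=\F_q^{2k}\times\F_2$ and leave the remaining vertices isolated. For $x\in\F_q$ let $\nu(x)=(x,x^3,\dots,x^{4k-1})$. We need two standard facts.
\begin{enumerate}
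\item If $x_1,\dots,x_m$ are distinct and nonzero and $1\le m\le4k$, then $\sum_i\nu(x_i)\ne0$. Otherwise, by squaring, all power sums of degrees $1,\dots,4k$ would vanish, contradicting the nonsingularity of a Vandermonde matrix.
\item Weil's bound \cite[Theorem 5.38]{LN}: if $g\in\F_q[x]$ has odd degree $m$, then $|\sum_x(-1)^{\Tr g(x)}|\le(m-1)\sqrt q$.
\end{enumerate}

For $b\in\{0,1\}$ let $S_b=\{x:\Tr(x^{4k+1})=b\}$. Note that $0\in S_0$. The indicator of $S_b$ is $\frac12(1+(-1)^{b+\Tr(x^{4k+1})})$. Fact 2 therefore gives $|S_b|\ge q/2-2k\sqrt q\ge q/4$ for large $q$, and
\[
\Big|\sum_{x\in S_b}(-1)^{\Tr\langle a,\nu(x)\rangle}\Big|\le4k\sqrt q\qquad\text{for all nonzero }a\in\F_q^{2k}.
\]
So the average $\mu_b(a)$ of this character over $S_b$ satisfies $\mu_b(a)^2\le\lambda:=256k^2/q$.

Let $H_b$ give the pair $\{z,z'\}$ the weight $\Pr[z+z'=(\nu(x)+\nu(y),1)]$, where $x,y$ are independent and uniform in $S_b$. Every weighted degree is $1$. Both graphs are Cayley graphs, so the characters of $Z$, indexed by $(a,c)\in\F_q^{2k}\times\F_2$, are common eigenvectors of their Laplacians. The eigenvalues are $1-(-1)^c\mu_b(a)^2$. For $a=0$ they do not depend on $b$, and for $a\ne0$ they lie in $[1-\lambda,1+\lambda]$. For large $q$ it follows that $H_0$ is connected and that $H_0,H_1$ are spectrally $4\lambda$-close.

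Let $d$ be the hop distance in $H_0$. Consider an edge of $H_1$ with difference $(\nu(x)+\nu(y),1)$, where $x\ne y$ lie in $S_1$. Because of the last coordinate, any path in $H_0$ between its ends has odd length. A path of length at most $2k-1$ would express $\nu(x)+\nu(y)$ as a sum of at most $4k-2$ vectors $\nu(w)$ with $w\in S_0$. After removing zeros and repeated pairs, this contradicts Fact 1. So the edge has length at least $2k+1$.

Such edges carry at least a $1-4/q$ fraction of the weight of $H_1$, and the two graphs have equal total weight. Hence $H_1(d)\ge(1-4/q)(2k+1)H_0(d)$. Take $H=H_0$ and $G=(1-1/q)H_1+H_0/q$. These graphs are still spectrally $4\lambda$-close, $H$ is a reweighted subgraph of $G$, and Theorem~\ref{thm:dual} gives $\cg_H(G)\ge2k+1-o(1)$.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $W$ be the random walk matrix of a constant-degree regular expander multigraph on $V$, with all nontrivial eigenvalues in $[-\frac12,\frac12]$. Put $t=\lceil\log_2(2/\e)\rceil$, and let $H_{uv}=(W^t)_{uv}$ and $G_{uv}=1/n$. On the vectors orthogonal to the constants, $L_G$ is the identity and $L_H=I-W^t$ has eigenvalues in $1\pm\e/2$. So the graphs are spectrally $\e$-close.

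Let $d$ be the hop distance in $H$, so that $H(d)\le n/2$. Each vertex has $2^{O(t)}$ neighbors in $H$, and therefore at least half of all pairs are at distance $\Omega(1+(\log n)/t)$. Hence $G(d)=\Omega(1+(\log n)/t)\,H(d)$, and Theorem~\ref{thm:dual} gives the claim.
\end{proof}

\end{document}
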